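\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\hG}{\widehat G}
\newcommand{\ee}{\mathbf e}
\newcommand{\slr}{\mathfrak{sl}_r}
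\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt,topsep=4pt}

\title{\bfseries Sobolev Regularity of Lyapunov Exponents and\\[0.2em]
Absolutely Continuous Density of States for Mixed Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle\vspace{-3em}

\begin{abstract}
We consider smooth mixed random--quasiperiodic $\SL_r(\RR)$ cocycles in a finite-state Markov environment. The noise may be finitely supported, and the frequencies need satisfy no Diophantine condition. Assuming an ergodic base, Zariski dense holonomy, and a simple top exponent, we prove an alternative: either the cocycle preserves a connection over the torus, or its top Lyapunov exponent is locally of class $W^{1,p}$, for some $p>1$, along every smooth curve through it. In the second case the exponent is absolutely continuous and almost everywhere differentiable, where only H\"older continuity was known. The first case cannot be discarded. The proof rests on an exponential deviation estimate in the phase that holds for all parameters simultaneously. As an application, adding any nonconstant smooth quasiperiodic potential to the one-dimensional Anderson--Bernoulli model makes its density of states absolutely continuous, with an $L^p$ density, at every nonzero coupling.
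\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 37H15; Secondary 47B80, 60B20, 82B44.\par
\vspace{0.3em}
\noindent\textbf{Keywords.}
mixed cocycles, Lyapunov exponents, Sobolev regularity, density of states, Anderson--Bernoulli model.

\section{Introduction}\label{secintro}

The top Lyapunov exponent of a strongly irreducible and contracting random matrix product is H\"older continuous in the matrices \cite{LePage}. For singular noise, little more is true. In the Anderson--Bernoulli model the H\"older exponent deteriorates as the coupling grows \cite{ST}, and the density of states can have a singular component \cite{CKM}. A mixed random--quasiperiodic cocycle has one continuous degree of freedom in addition to its noise, namely the phase. Does the exponent of such a cocycle inherit the roughness of the random model, or does the phase remove it? We show that the phase removes it, unless a rigid geometric obstruction is present.

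Mixed cocycles were introduced by Cai, Duarte, and Klein \cite{CDKmodel}, who proved H\"older continuity of the top exponent in \cite{CDKholder}. Liu, Chen, and Zheng \cite{LCZ} obtained exponential deviation estimates and H\"older continuity when the one-step law is driven by a finite-state Markov chain. Barrientos \cite{Barrientos} proved H\"older continuity for general random bundle maps. Analytic dependence is known when only probability weights vary; see \cite{Tall} and its references. When the matrices or frequencies vary, we know of no earlier result beyond H\"older continuity for mixed cocycles with singular noise outside the uniformly hyperbolic regime.

We use the finite-state setting of \cite{LCZ}, which includes independent compositions. At each step a random letter selects a translation of $\TT^d$ and a matrix field $\TT^d\to\SL_r(\RR)$, both depending smoothly on a real parameter $t$. We write $B_n(t,\theta)$ for the product of the first $n$ matrices at the initial phase $\theta$, and $L_1(t)\ge L_2(t)$ for the two largest exponents. A word $w$ has a total translation $a_w$ and a matrix field $A_w$. The cocycle is \emph{flat} if, for each coordinate $i$, some smooth $X:\TT^d\to\slr$ satisfies
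\begin{equation}\label{eqflat}
 \partial_iA_w(\theta)=X(\theta+a_w)A_w(\theta)-A_w(\theta)X(\theta)
\end{equation}
for all words $w$ that are loops at a fixed environment state. Cocycles conjugate to phase-independent ones are flat. Two loops with the same letters have the same translation, and the quotients of their matrices generate a \emph{holonomy group}.

Suppose that at $t=t_0$ the base is ergodic, the holonomy is Zariski dense, $L_1>L_2$, and the cocycle is not flat. We prove in Theorem~\ref{thmsobolev} that
\begin{equation}\label{eqintro-sobolev}
 L_1\in W^{1,p}(J)\qquad\text{for some $p>1$ and some neighborhood $J$ of $t_0$}.
\end{equation}
The derivative $L_1'$ is an exponentially fast limit of finite-time derivatives. The curve is arbitrary: it need not be monotone, and it may move the frequencies. For $r=2$, the density and gap hypotheses follow from the absence of an invariant family of projective measures (Corollary~\ref{cortwo}).

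The main step is a deviation estimate in which the supremum over the parameter is inside the expectation. Write $\theta=(y,\theta')$, where $y$ is a coordinate in which \eqref{eqflat} has no solution. Theorem~\ref{thmuniform} gives
\begin{equation}\label{eqintro-uniform}
 \EE\,\sup_{t\in J}\ \Leb\left\{y:
 \frac{\|\wedge^2B_n(t,\theta)\|}{|B_n(t,\theta)\ee|^2}>e^{-cn}\right\}\le Ce^{-cn},
\end{equation}
where $\ee$ is a fixed unit vector. The estimates of \cite{LCZ} concern one parameter at a time. The distinction matters: for independent products in a monotone family, Gorodetski and Kleptsyn \cite{GK} showed that almost every sample has a dense set of exceptional parameters in the nonuniformly hyperbolic region. At such a parameter, a direction expanded by the past meets a direction contracted by the future. We prove that for a nonflat cocycle these meetings are, with high probability, transversal in the phase, so that they affect very few phases. A variation bound for semialgebraic functions then turns \eqref{eqintro-uniform} into \eqref{eqintro-sobolev}.

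Several tools are adapted from earlier work. Lemma~\ref{lemenergy} follows the energy method of Gorodetski, Kleptsyn, and Monakov \cite{GKM}. Escape from subvarieties is known for identically distributed walks on semisimple groups \cite{Aoun,HS}; we need a version for nonstationary walks on a group of jets. Piecewise Taylor approximation goes back to Yomdin \cite{Yomdin}, and semialgebraic control of exceptional parameters to Bourgain and Goldstein \cite{BG}. Transversality in the phase also underlies the work of Goldstein and Schlag \cite{GS} discussed next.

Our application concerns the operators
\[
 (Hu)_n=-u_{n+1}-u_{n-1}+\bigl(v(\theta+n\alpha)+\zeta_n\bigr)u_n
\]
with bounded, nonconstant, independent, identically distributed noise $\zeta_n$. By Theorem~\ref{thmschrodinger}, the density of states has an $L^p$ density for every nonconstant $v\in C^\infty(\TT^d)$ and every ergodic frequency $\alpha$. Without noise, absolute continuity is known in settings such as the noncritical almost Mathieu operator \cite{AD}, and analytic one-frequency potentials with positive exponent at almost every Diophantine frequency \cite{GS}. Without $v$, Bourgain \cite{Bourgain} obtained smoothness of the Bernoulli density of states inside the band for certain small algebraic couplings. Here the noise may be Bernoulli and arbitrarily strong, while $v$ is arbitrarily weak. The theorem also covers random frequencies without additive noise, and it gives absolute continuity for the moving-law Schr\"odinger model of \cite{LCZ} whenever $v$ is smooth and nonconstant.

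Section~\ref{secsetup} introduces the model and its hypotheses. Section~\ref{secescape} proves the escape estimate, and Section~\ref{sectangency} deduces contraction and the rarity of tangencies. Sections~\ref{secuniform} and~\ref{secsobolev} prove \eqref{eqintro-uniform} and \eqref{eqintro-sobolev}. Section~\ref{secschrodinger} treats Schr\"odinger operators and shows that $p$ cannot in general exceed $2$.

\section{Smooth mixed cocycles, holonomy, and flatness}\label{secsetup}
We fix the model and express nonflatness as Zariski density in a group of jets. Rearranging letters then exposes independent matrices inside the mixed product.

\subsection{The cocycle model}
Let $\Pi$ be an irreducible aperiodic transition matrix on a finite set $S$, with stationary law $\pi$. Let $(\nu_s)_{s\in S}$ be probability measures on a compact metric space $\Xi$. A \emph{letter} is a pair $x=(s,\xi)$ with $\xi\in\supp\nu_s$. Under $\PP_s$, the letters $x_j=(s_j,\xi_j)$, $j\ge1$, are sampled as follows: $(s_j)$ is the Markov chain with $s_1=s$, and, given the chain, the $\xi_j$ are independent with laws $\nu_{s_j}$. Put $\PP=\sum_s\pi_s\PP_s$ and $\cF_j=\sigma(x_1,\dots,x_j,s_{j+1})$.

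A \emph{smooth family} over an open interval $T$ is a pair of maps
\[
 \alpha:T\times\Xi\to\TT^d,\qquad A:T\times\Xi\times\TT^d\to\SL_r(\RR),\qquad r\ge2,
\]
all of whose derivatives in $(t,\theta)$ exist and are jointly continuous. For a word $w=x_1\cdots x_n$, set
\[
 a_w=\sum_{j\le n}\alpha(t,\xi_j),\qquad
 A_j=A(t,\xi_j,\theta+a_{x_1\cdots x_{j-1}}),\qquad
 A_w(\theta)=A_n\cdots A_1 .
\]
For the random letters we write $B_{i,j}=A_j\cdots A_{i+1}$ and $B_n=B_{0,n}$. Matrix norms are Hilbert--Schmidt norms, $\ee$ is the first basis vector, and $\dd\theta$ is Haar probability. The exponents are defined, for every $t$, by
\[
 L_1(t)=\lim_{n\to\infty}\frac1n\int\EE\log\|B_n\|\dd\theta,\qquad
 L_1(t)+L_2(t)=\lim_{n\to\infty}\frac1n\int\EE\log\|\wedge^2B_n\|\dd\theta .
\]

\subsection{Holonomy and flatness}
A word $x_1\cdots x_n$ \emph{leads from $s$ to $s'$} if $s_1=s$ and all transitions in $s_1,\dots,s_n,s'$ have positive probability. Fix $s_*\in S$ and $t_0\in T$. A \emph{loop} is a word leading from $s_*$ to $s_*$. For loops, $w\sim w'$ means that $w'$ is a rearrangement of $w$. In that case $a_w=a_{w'}$.

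\begin{definition}[Holonomy and flatness]\label{defflat}
At $t=t_0$, the \emph{holonomy group} $\Gamma_\theta$ is generated by the matrices $A_w(\theta)^{-1}A_{w'}(\theta)$ with $w\sim w'$. The cocycle is \emph{flat} if for each $i\le d$ there is a smooth $X:\TT^d\to\slr$ satisfying \eqref{eqflat} for all loops $w$.
\end{definition}

Our hypotheses concern only the cocycle at $t_0$:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item the translations of loops are dense in $\TT^d$;
\item $\Gamma_{\theta_*}$ is Zariski dense in $\SL_r$ for some $\theta_*\in\TT^d$;
\item the cocycle is not flat;
\item $L_1(t_0)>L_2(t_0)$.
\end{enumerate}
We assume (H1)--(H3) from here through Section~\ref{secuniform}, and (H4) from Lemma~\ref{lemcontraction} through that section. We order the coordinates so that \eqref{eqflat} has no solution for $i=1$. A dot denotes $\partial_1$.

\begin{remark}[Checking the hypotheses]\label{remhyp}
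Ergodicity of the mixed base implies (H1). Indeed, the loop translations form a semigroup, whose closure is a subgroup. If a nontrivial character $\phi$ vanishes on it, then $\phi(a_w)$ takes a single value $b(s)$ on words from $s_*$ to $s$, and $\phi(\theta)-b(s)$ is a nonconstant invariant function. Condition (H3) holds as soon as the trace of $Y=A_w^{-1}A_{w'}$ is nonconstant for one pair $w\sim w'$, since \eqref{eqflat} gives $\partial_iY=XY-YX$.
\end{remark}

\begin{lemma}[Phase dynamics]\label{lemphase}
Let $t=t_0$, $n\ge1$, and $s\in S$. The translations of words from $s$ to $s_*$ with length divisible by $n$ are dense. If $\mathsf P\psi(s,\theta)=\EE_s\psi(s_{n+1},\theta+a_{x_1\cdots x_n})$, then the Ces\`aro means of $\mathsf P^j\psi$ converge uniformly to $\int\psi\dd\pi\dd\theta$ for every $\psi\in C(S\times\TT^d)$.
\end{lemma}
\begin{proof}
Aperiodicity gives one such word. Appending $n$th powers of loops gives a dense set of translations, by (H1) and $n\TT^d=\TT^d$. Since $\mathsf P$ commutes with translations, the Ces\`aro means are equicontinuous. Any limit is $\mathsf P$-invariant. By the first assertion, it attains both its maximum and its minimum on all of $\{s_*\}\times\TT^d$. It is therefore constant, and stationarity identifies the constant.
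\end{proof}

Let $\hG\cong\SL_r(\RR)\ltimes\slr$ be the real algebraic group of pairs $(A,\dot A)$ with $A\in\SL_r(\RR)$ and $\dot AA^{-1}\in\slr$, with product $(B,\dot B)(A,\dot A)=(BA,B\dot A+\dot BA)$. It is perfect and is generated by unipotent one-parameter subgroups. The jets $\widehat A_w=(A_w,\dot A_w)$ and $\widehat B_{i,j}=(B_{i,j},\dot B_{i,j})$ multiply in $\hG$. This group acts linearly on $\slr\oplus\RR$ by
\[
 (A,\dot A)\cdot(X,b)=\bigl((AX+b\dot A)A^{-1},b\bigr).
\]
For $i=1$, equation \eqref{eqflat} reads $\widehat A_w(\theta)\cdot(X(\theta),1)=(X(\theta+a_w),1)$.

\begin{lemma}[Zariski density of jets]\label{lemjets}
There are loops $w_0\sim w_1\sim\dots\sim w_q$ such that, for $\gamma_i=\widehat A_{w_i}(t_0,\theta_*)$, the elements $\gamma_0^{-1}\gamma_i$ generate a Zariski dense subgroup of $\hG$.
\end{lemma}
\begin{proof}
\emph{No fixed vector.} Let $\widehat\Gamma_\theta$ be generated by $\widehat A_w(\theta)^{-1}\widehat A_{w'}(\theta)$ with $w\sim w'$. For a loop $z$ we have $zw\sim zw'$, and hence
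\[
 \widehat\Gamma_{\theta+a_z}\subset\widehat A_z(\theta)\,\widehat\Gamma_\theta\,\widehat A_z(\theta)^{-1}.
\]
In any representation of $\hG$, the set of phases at which $\widehat\Gamma_\theta$ fixes a nonzero vector is thus closed and invariant under loop translations. By (H1) it is empty or all of $\TT^d$. For $\slr$ it is empty by (H2). If it were all of $\TT^d$ for $\slr\oplus\RR$, each $\widehat\Gamma_\theta$ would fix a unique vector $(X(\theta),1)$. Locally, $X$ is the unique solution of a finite linear system with smooth coefficients, so it is smooth. Uniqueness and the displayed inclusion then give \eqref{eqflat} with $i=1$, contrary to (H3). Thus $\widehat\Gamma_{\theta_*}$ fixes no nonzero vector in $\slr\oplus\RR$.

\emph{Finitely many loops.} A Zariski dense subgroup of $\SL_r(\RR)$ contains a finitely generated Zariski dense subgroup \cite[Theorem~3]{Tits}. We can therefore choose finitely many pairs $u_j\sim u_j'$ whose quotients generate a subgroup of $\widehat\Gamma_{\theta_*}$ with dense image in $\SL_r$ and no nonzero fixed vector in $\slr\oplus\RR$. Append to both $u_j$ and $u_j'$ all the words $u_k$, $k\ne j$, in the same order. The quotients are unchanged, and all resulting loops are rearrangements of one another. These are the $w_i$.

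\emph{Density.} The complex Zariski closure of this subgroup maps onto $\SL_r(\mathbb C)$. The kernel is an invariant subspace of $\slr(\mathbb C)$, so it is zero or everything. If it were zero, the closure would be isomorphic to $\SL_r(\mathbb C)$. Complete reducibility would then give a fixed vector $(X,1)$, and its real part would also be fixed. Hence the kernel is everything.
\end{proof}

\subsection{Rearrangements and independent blocks}
Let $\ell$ be the length of $w_0$. A \emph{block} is a set of $\ell$ consecutive times, and its jet is the corresponding $\widehat B_{i,i+\ell}$. Given a finite sequence of consecutive blocks, let $\cD$ be generated by all letters outside them and, for each block, its first state and the unordered collection of its letters. The phase at the start of each block is $\cD$-measurable.

\begin{lemma}[Good blocks]\label{lemblocks}
Conditionally on $\cD$, the jets of the blocks are independent. For every $\delta>0$ there are $\kappa\in(0,1)$, $c,C>0$, and a neighborhood $J$ of $t_0$ with the following property. For all $t\in J$, $\theta$, and $s$, some blocks can be declared \emph{good}, in a $\cD$-measurable way, so that:
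\begin{enumerate}
\item the conditional law of the jet of a good block dominates $\frac\kappa{q+1}\sum_i\delta_{g_i}$ for some $g_0,\dots,g_q$ with $\|g_i-\gamma_i\|<\delta$;
\item any $m$ consecutive blocks include at least $\kappa m$ good ones with $\PP_s$-probability at least $1-Ce^{-cm}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The law of $x_1,\dots,x_n$ has density $\mathbf 1_{s_1=s}\prod_j\Pi_{s_js_{j+1}}$ with respect to the permutation-invariant measure $(\sum_{s'}\delta_{s'}\otimes\nu_{s'})^{\otimes n}$. Given $\cD$, this density factors over the blocks, which proves independence. Every ordering of a block with positive conditional probability has probability at least $\Pi_{\min}^\ell/\ell!$, where $\Pi_{\min}$ is the smallest positive entry of $\Pi$.

Call a block good if it begins with the state $s_*$ at a phase close to $\theta_*$, is followed by the state $s_*$, and has a rearrangement with the same states as $w_0$ and letters close to those of $w_0$. The permutations that produce $w_0,\dots,w_q$ then give (i), provided that $t$ is close to $t_0$.

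By Lemma~\ref{lemphase} and compactness, there are $R$ and $p_0>0$ such that, from every state and phase and for all $t$ near $t_0$, one of the next $R$ blocks is good with probability at least $p_0$. The Markov property and comparison with a binomial variable give (ii), after decreasing $\kappa$.
\end{proof}

From now on, $J$ is a compact neighborhood of $t_0$ that is shrunk finitely many times. The constants $c,C>0$ may change from line to line. They do not depend on $t\in J$, the initial state or phase, or the lengths and vectors under consideration.

\section{Escape from subvarieties}\label{secescape}
A polynomial in the jet of a product of length $m$ is rarely smaller than a fixed exponential in $m$. We first prove a small-ball estimate and then argue by induction on the dimension of a subspace.

\subsection{An energy estimate}
The following is a variant of the nonstationary theorem in \cite{GKM}, in which only a positive fraction of the steps need be random. We include a proof based on their energy method.

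\begin{lemma}[Small balls]\label{lemenergy}
Let $Y$ be a compact subset of a Euclidean space, let $M\ge2$, and let $h_0,\dots,h_q$ be homeomorphisms of $Y$. Suppose that no probability measure has the same image under all the $h_i$. Then there is $\delta>0$ such that, for each $\kappa\in(0,1)$, the following holds with some $c,C>0$.

Let $f_1,\dots,f_m$ be independent random $M$-bi-Lipschitz homeomorphisms of $Y$. Suppose that at least $\kappa m$ of their laws dominate a measure $\frac\kappa{q+1}\sum_i\delta_{g_i}$ with $\|g_i-h_i\|_\infty<\delta$. Then
\[
 \sup_{z,z'\in Y}\PP\bigl\{|f_m\cdots f_1z-z'|\le M^{-2m}\bigr\}\le Ce^{-cm}.
\]
\end{lemma}
\begin{proof}
For $\varrho>0$ and $0<\sigma<1$, set $\mathsf k(z,z')=(\varrho+|z-z'|)^{-\sigma}$. This kernel is positive definite, being a mixture of the kernels $e^{-\tau|z-z'|}$. Put $\langle\mu,\mu'\rangle=\iint\mathsf k\dd\mu\dd\mu'$ and $\|\mu\|^2=\langle\mu,\mu\rangle$. An $M$-bi-Lipschitz map changes $\mathsf k$ by a factor between $M^{-\sigma}$ and $M^\sigma$.

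\emph{One step.} We claim that there are $\delta,\rho,\sigma_0,C_0>0$ such that
\begin{equation}\label{eqenergy}
 \Bigl\|\frac1{q+1}\sum_ig_i\mu\Bigr\|^2\le(1-\rho)\|\mu\|^2
\end{equation}
for all $\varrho$, all $\sigma\le\sigma_0$, all $M$-bi-Lipschitz tuples within $\delta$ of $(h_i)$, and all probabilities $\mu$ with $\|\mu\|^2\ge C_0$. Otherwise there is a sequence of counterexamples with $\sigma,\rho\to0$, $g_i\to h_i$, and $\|\mu\|\to\infty$. Since $\|g_i\mu\|^2\le M^\sigma\|\mu\|^2$, the parallelogram identity gives $\|g_i\mu-g_0\mu\|=o(\|\mu\|)$.

Fix a Lipschitz function $0\le\varphi\le1$. For probabilities $\lambda,\lambda'$, positivity of $\mathsf k$ gives $\|\varphi\lambda\|\le\|\lambda\|$. Also $\langle\varphi\lambda,\lambda'\rangle-\langle\lambda,\varphi\lambda'\rangle=O(1)$, because $|z-z'|\mathsf k(z,z')$ is bounded. Hence
\[
 |\langle\varphi\lambda,\lambda\rangle-\langle\varphi\lambda',\lambda'\rangle|
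 \le(\|\lambda\|+\|\lambda'\|)\|\lambda-\lambda'\|+O(1).
\]
Apply this with $\lambda=g_i\mu$ and $\lambda'=g_0\mu$. Define a probability $\tilde\mu$ by $\int\varphi\dd\tilde\mu=\langle\varphi\mu,\mu\rangle/\|\mu\|^2$. As $M^\sigma\to1$, we obtain $\int(\varphi\circ g_i-\varphi\circ g_0)\dd\tilde\mu\to0$. A weak limit of $\tilde\mu$ therefore has the same image under all the $h_i$, a contradiction.

\emph{Iteration.} Take $\varrho=M^{-2m}$, and let $\mathcal E_j$ be the squared norm of the law of $f_j\cdots f_1z$. Convexity gives $\mathcal E_j\le M^\sigma\mathcal E_{j-1}$ at every step. At the distinguished steps, \eqref{eqenergy} gives $\mathcal E_j\le M^\sigma\bigl((1-\kappa\rho)\mathcal E_{j-1}+C_0\bigr)$. Since $\mathcal E_0=M^{2\sigma m}$,
\[
 \mathcal E_m\le M^{\sigma m}\Bigl((1-\kappa\rho)^{\kappa m}M^{2\sigma m}+\frac{C_0}{\kappa\rho}\Bigr)\le CM^{\sigma m}
\]
once $\sigma$ is small enough. If a ball of radius $\varrho$ has mass $b$, then $b^2(3\varrho)^{-\sigma}\le\mathcal E_m$. Thus $b^2\le CM^{-\sigma m}$.
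\end{proof}

\subsection{Polynomials in the jet}
Let $\cP_k$ be the space of functions on $\hG$ given by polynomials of degree at most $k$ in the entries of $(A,\dot A)$, with a fixed Euclidean norm. Translation by $g$ changes this norm by a factor at most polynomial in $\|g\|$.

For an interval $I$ of times, a random variable is \emph{$I$-symmetric} if it is a Borel function of the letters that is invariant under permuting the letters in $I$. Products and jets over intervals disjoint from $I$ are $I$-symmetric. Every $I$-symmetric variable is $\cD$-measurable when the blocks lie in $I$.

\begin{proposition}[Escape from subvarieties]\label{propescape}
For every $k$ there are $\Lambda,c,C>0$ and a neighborhood $J$ of $t_0$ such that, for $t\in J$, every interval $I=\{i+1,\dots,i+m\}$, and every $I$-symmetric random $P\in\cP_k$,
\[
 \PP_s\bigl\{|P(\widehat B_{i,i+m})|<e^{-\Lambda m}\|P\|\bigr\}\le Ce^{-cm}.
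\]
\end{proposition}
\begin{proof}
Let $V=\cP_k^*$ and $N=\dim V$, and let $z\in V$ be evaluation at the identity. The group $\hG$ acts on $V$ so that $gz$ is evaluation at $g$. The orbit of $z$ spans $V$. For $1\le j<N$, let $E_j$ be the space of $\hG$-fixed vectors in $\wedge^jV$, and let $Y_j$ be the projective space of $\wedge^jV/E_j$.

\emph{No invariant measure on $Y_j$.} The quotient $\wedge^jV/E_j$ has no nonzero fixed vector. Indeed, if $\omega$ is fixed modulo $E_j$, then $g\mapsto g\omega-\omega$ is a homomorphism from the perfect group $\hG$ to $E_j$, and so it vanishes. The stabilizer of a probability measure on a real projective space is a real algebraic group \cite[Theorem~3.2.4]{Zimmer}. By Lemma~\ref{lemjets}, a measure on $Y_j$ invariant under all $\gamma_0^{-1}\gamma_i$ would be $\hG$-invariant. Every projective orbit of a unipotent flow converges to a fixed point, so Poincar\'e recurrence would place this measure on $\hG$-fixed vectors. There are none. Lemma~\ref{lemenergy} therefore applies to the maps $h_i=\gamma_i^{-1}$ on each nonempty $Y_j$.

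\emph{Conditioning.} We may assume that $m$ is large. Starting at the beginning of $I$, take $N-1$ consecutive runs of $\lfloor m/(N\ell)\rfloor$ blocks each. Use Lemma~\ref{lemblocks} with $\delta$ small enough for all the spaces $Y_j$. Outside an event of probability $Ce^{-cm}$, each run has a proportion at least $\kappa$ of good blocks. Condition on such a value of $\cD$. The jets $g^{(1)},\dots,g^{(N-1)}$ of the runs are then independent. These jets, their products, and their inverses act on the exterior powers of $V$ with norm at most $e^{Cm}$. Put $z_j=g^{(j)}\cdots g^{(1)}z$. We claim that, for suitable $\Lambda_j,c_j>0$,
\begin{equation}\label{eqinduction}
 \sup_{\dim W=j}\PP\bigl\{\dist(z_j,W)<e^{-\Lambda_jm}\bigr\}\le Ce^{-c_jm}\qquad(0\le j<N).
\end{equation}
The case $j=0$ is clear. Let $j\ge1$, and let $\omega$ be a unit $j$-vector representing $W$, so that $\dist(z_j,W)=|z_j\wedge\omega|$.

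\emph{Nearly invariant subspaces.} The map $\omega_0\mapsto z\wedge\omega_0$ is injective on $E_j$. For if $z\wedge\omega_0=0$, then $gz\wedge\omega_0=0$ for every $g$. Hence $V\wedge\omega_0=0$, and $\omega_0=0$ because $j<N$. Now suppose that $|\omega-\omega_0|\le e^{-\Lambda'm}$ for some $\omega_0\in E_j$. Writing $z_j=gz$, we get
\[
 |z_j\wedge\omega|\ge|g(z\wedge\omega_0)|-|z_j|e^{-\Lambda'm}\ge ce^{-Cm}-Ce^{(C-\Lambda')m}.
\]
For a large fixed $\Lambda'$, the event in \eqref{eqinduction} is then empty if $\Lambda_j$ is large.

\emph{Other subspaces.} Suppose that $\dist(\omega,E_j)>e^{-\Lambda'm}$. Let $g=g^{(j)}$, let $\tilde g$ be an independent copy, and put $W'=g^{-1}W$ and $W''=\tilde g^{-1}W$. By the Cauchy--Schwarz inequality, the square of the probability in \eqref{eqinduction} is at most the probability that
\begin{equation}\label{eqboth}
 \dist(z_{j-1},W')+\dist(z_{j-1},W'')\le e^{(C-\Lambda_j)m}.
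\end{equation}
By Lemma~\ref{lemenergy}, the classes of $g^{-1}\omega$ and $\tilde g^{-1}\omega$ in $Y_j$ are at least $e^{-Cm}$ apart, outside an event of probability $Ce^{-cm}$. The unit $j$-vectors of $W'$ and $W''$ lie at distance at least $e^{-Cm}$ from $E_j$. It follows that $W'$ and $W''$ are at least $e^{-Cm}$ apart in the Grassmannian. Equivalently, the orthogonal projection $W'\to(W'')^\perp$ has norm at least $e^{-Cm}$.

Let $W_0\subset W'$ be the orthogonal complement of a top singular vector of this projection. Then \eqref{eqboth} implies $\dist(z_{j-1},W_0)\le e^{(C-\Lambda_j)m}$, with a larger $C$ that is independent of $\Lambda_j$. The subspace $W_0$ has dimension $j-1$ and is independent of $z_{j-1}$. Taking $\Lambda_j>\Lambda_{j-1}+C$ completes the induction.

\emph{Conclusion.} Absorbing the unused steps of $I$, write $P(\widehat B_{i,i+m})=P'(g^{(N-1)}\cdots g^{(1)})$. Here $P'$ is $\cD$-measurable and $\|P'\|\ge e^{-Cm}\|P\|$. Apply \eqref{eqinduction} to the hyperplane annihilated by $P'$.
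\end{proof}

\section{Contraction and tangencies at a fixed parameter}\label{sectangency}
The escape estimate and the gap give projective contraction for the cocycle and its transpose. We then show that the hyperplane of slow growth is unlikely to be tangent, in the phase, to any member of a prescribed polynomial family of directions.

\subsection{Projective contraction}
For $u\ne0$, set
\[
 \chi(B,u)=\frac{\|\wedge^2B\|\,|u|^2}{|Bu|^2}.
\]
This ratio satisfies $\chi(B'B,u)\le\chi(B',Bu)\chi(B,u)$, and $|\log\chi(B_{i,j},u)|\le M_0(j-i)$ for $i<j$ and a constant $M_0$.

\begin{lemma}[Directional and operator growth]\label{lemnorm}
For every $\eps>0$ there are $c,C>0$ such that every $\{1,\dots,m\}$-symmetric unit vector $u$ satisfies
\[
 \PP_s\bigl\{\min(|B_mu|,|B_m^{\mathsf T}u|)<e^{-\eps m}\|B_m\|\bigr\}\le Ce^{-cm}.
\]
\end{lemma}
\begin{proof}
Let $j=\lfloor\eps'm\rfloor\ge1$, and let $b$ be the longest row of $B_{j,m}$. The polynomial $P(A,\dot A)=\langle b,Au\rangle$ is $\{1,\dots,j\}$-symmetric, and $\|P\|\ge c|b|\ge e^{-Cj}\|B_m\|$. Since $|B_mu|\ge|P(\widehat B_j)|$, Proposition~\ref{propescape} with $k=1$ gives the first bound when $\eps'$ is small. For the transpose, use the last $j$ times and the longest column of $B_{m-j}$.
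\end{proof}

\begin{lemma}[Contraction]\label{lemcontraction}
There are $c_0\in(0,1)$, $C>0$, and a neighborhood $J$ of $t_0$ such that, for $t\in J$, every fixed $u\neq0$, and every $\{1,\dots,m\}$-symmetric $u'\neq0$,
\[
 \PP_s\{\chi(B_m,u)>e^{-c_0m}\}+\PP_s\{\chi(B_m^{\mathsf T},u')>e^{-c_0m}\}\le Ce^{-c_0m}.
\]
\end{lemma}
\begin{proof}
At $t=t_0$, Lemma~\ref{lemnorm} gives, for all large $n$,
\[
 \sup_u\EE_s\log\chi(B_n,u)\le\psi(s,\theta):=\EE_s\log\frac{\|\wedge^2B_n\|}{\|B_n\|^2}+3\eps n .
\]
The mean of $\psi$ is $(L_2-L_1+3\eps+o(1))n$. By (H4), we can fix $\eps$ and $n$ so that it is negative. Submultiplicativity and the Markov property give $\sup_u\EE_s\log\chi(B_{Nn},u)\le\sum_{j<N}\mathsf P^j\psi$. By Lemma~\ref{lemphase}, this sum is at most $-2$ everywhere for some $N$. By continuity, $\EE_s\log\chi(B_{Nn},u)\le-1$ for all $s,\theta,u$ and all $t$ near $t_0$.

The logarithms of $\chi$ over successive intervals of length $Nn$ are thus bounded variables with conditional expectations at most $-1$. Azuma's inequality proves the first estimate. The second follows, after decreasing $c_0$, from Lemma~\ref{lemnorm} and $\|\wedge^2B\|/\|B\|^2\le\chi(B,u)$.
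\end{proof}

\subsection{Tangencies}
A \emph{vector jet} is a pair $\hat u=(u,\dot u)\in\RR^{2r}$. For $g=(A,\dot A)$, put $g^{\mathsf T}\hat u=(A^{\mathsf T}u,A^{\mathsf T}\dot u+\dot A^{\mathsf T}u)$. A \emph{rescaling} is a map $(u,\dot u)\mapsto(\lambda u,\lambda\dot u+\mu u)$ with $\lambda>0$. If $u\ne0$, the \emph{normalization} of $\hat u$ is its unique rescaling with $|u|=1$ and $\dot u\perp u$. This is the jet of the unit vector $u/|u|$. We write
\[
 \hat u\perp\hat b\quad\text{if}\quad\langle u,b\rangle=0\ \text{ and }\ \langle\dot u,b\rangle+\langle u,\dot b\rangle=0 .
\]
This relation is invariant under rescaling either jet. Let $\hat v_{i,j}$ be the normalized jet of $B_{i,j}^{\mathsf T}\ee$.

\begin{lemma}[Tails of the phase derivative]\label{lemtame}
For all $m\ge0$ and $j\ge1$, we have $\PP_s\{|\hat v_{0,m}|>e^{Cj}\}\le Ce^{-cj}$.
\end{lemma}
\begin{proof}
Let $u_i=B_{i,m}^{\mathsf T}\ee$, which is $\{1,\dots,i\}$-symmetric. Then $u_0=B_i^{\mathsf T}u_i$ and $\dot u_0=\sum_{i<m}B_i^{\mathsf T}\dot A_{i+1}^{\mathsf T}u_{i+1}$, with $|u_{i+1}|\le C|u_i|$. Therefore
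\[
 |\dot v_{0,m}|=\frac{|u_0\wedge\dot u_0|}{|u_0|^2}\le C\sum_{i<m}\chi(B_i^{\mathsf T},u_i).
\]
Bound the terms with $i<j$ deterministically, and the others by Lemma~\ref{lemcontraction}.
\end{proof}

We use the Tarski--Seidenberg theorem in its uniform form \cite[Chapters~2 and~5]{BCR}. A set defined by a fixed first-order formula in polynomials of bounded degree has a quantifier-free description of bounded size, whatever the coefficients. If it is a subset of the line, it is a union of boundedly many intervals and points. If it has empty interior, it lies in the zero set of a nonzero polynomial of bounded degree.

For a polynomial curve $\hat b:\RR\to\RR^{2r}$, define
\[
 Z(\hat b)=\{\hat u:\ \hat u\perp\hat b(\tau)\text{ for some $\tau$ with }b(\tau)\ne0\}.
\]

\begin{proposition}[Tangencies are rare]\label{proptangency}
For every $k$ and $\beta>0$ there are $c,C>0$ and a neighborhood $J$ of $t_0$ such that, for $t\in J$, $h\ge1$, and every polynomial curve $\hat b$ of degree at most $k$,
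\[
 \PP_s\bigl\{\dist(\hat v_{0,h},Z(\hat b))\le e^{-\beta h}\bigr\}\le Ce^{-ch}.
\]
\end{proposition}
\begin{proof}
The set $Z=Z(\hat b)$ is a one-parameter semialgebraic union of subspaces of codimension two. It therefore has empty interior, and it lies in the zero set of a polynomial $Q$ of norm one and degree at most $k'=k'(k,r)$.

Let $j=\lfloor\eps h\rfloor\ge1$ and $\hat v=\hat v_{j,h}$. By Lemma~\ref{lemtame} and the Markov property, $|\hat v|\le e^{Cj}$ outside an event of probability $Ce^{-cj}$. Assume this bound. The jet $\hat u=\widehat B_j^{\mathsf T}\hat v$ has norm at most $e^{Cj}$, so it is a rescaling of $\hat v_{0,h}$ with $\lambda,|\mu|\le e^{Cj}$. Since $Z$ is invariant under rescaling, the event in the statement implies $\dist(\hat u,Z)\le e^{Cj-\beta h}$. For small $\eps$ it then implies
\begin{equation}\label{eqsmallQ}
 |Q(\widehat B_j^{\mathsf T}\hat v)|\le e^{Cj-\beta h},
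\end{equation}
with a larger $C$ that is independent of $\eps$.

The polynomial $P(g)=Q(g^{\mathsf T}\hat v)$ belongs to $\cP_{k'}$ and is $\{1,\dots,j\}$-symmetric. To bound its norm, put $P_0(g)=Q(g^{\mathsf T}(\ee,0))$. The map $g\mapsto g^{\mathsf T}(\ee,0)$ has open image, so the linear map $Q\mapsto P_0$ is injective and $\|P_0\|\ge c$. Choose a jet $g_0$ of rotations with $g_0^{\mathsf T}(\ee,0)=\hat v$ and $\|g_0\|\le C|\hat v|$. Then $P(g)=P_0(g_0g)$, and hence $\|P\|\ge e^{-Cj}$. For small $\eps$, \eqref{eqsmallQ} gives $|P(\widehat B_j)|<e^{-\Lambda j}\|P\|$. Apply Proposition~\ref{propescape}.
\end{proof}

\section{Exponential deviations uniform in the parameter}\label{secuniform}
We now allow the parameter to depend on the sample. After one failure of contraction, it is confined to a subexponential number of very short intervals. On these intervals it can be frozen, and later failures occur only at transversal crossings in the phase.

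\subsection{Piecewise polynomial approximation}
Fix $K\ge2$ and constants $(C_k)_{k\ge0}$. A smooth function of $(t,y)\in J\times[0,1]$ is \emph{$n$-regular} if its derivatives of order $k$ are bounded by $C_ke^{Kn}$ for every $k$. Write $\theta=(y,\theta')$ and fix $\theta'$. For $j\le n$, the derivatives of $A_j$ of order $k$ are $O(n^k)$. By the Leibniz rule, polynomials of fixed degree in the entries of the jets $\widehat B_{i,j}$, $j\le n$, are $n$-regular with deterministic constants.

\begin{lemma}[Components, crossings, and variation]\label{lemtaylor}
Let $\eps>0$, and let $n$ be large in terms of $\eps$, $K$, $(C_k)$, and $J$. Suppose that $P,Q$ are $n$-regular, $Q\ge e^{-Kn}$, and $e^{-Kn}\le\lambda\le1$.
\begin{enumerate}
\item For each $y$, the set $\{t:P/Q>2\lambda\}$ is covered by at most $e^{\eps n}$ subintervals of $J$ on which $P/Q>\lambda$.
\item For $f=P/\sqrt Q$ and each $t$, we have $\Leb\{y:|f|\le\lambda^2,\ |\dot f|\ge\lambda\}\le e^{\eps n}\lambda$.
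\item Suppose also that $P\ge e^{-Kn}$ and that $g=\log(P/Q)$ satisfies $|g|\le K$. Then
\[
 \int_J\left|\frac{\mathrm d}{\mathrm dt}\int_0^1g\dd y\right|\dd t
 \le e^{\eps n}\Bigl(\lambda+\sup_{t\in J}\Leb\{y:|g|>\lambda\}\Bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Divide $J\times[0,1]$ into $O(e^{2\eps n/3})$ rectangles with sides at most $e^{-\eps n/3}$. On each, replace $P,Q$ by Taylor polynomials $\tilde P,\tilde Q$ of degree $k$. For a fixed $k=k(\eps,K)$ and large $n$, this changes $P/Q$, $f$, and $g$ by at most $e^{-3Kn}$ in the $C^1$ norm. Denote the new functions by tildes. It suffices to prove the estimates on one rectangle, with a constant depending on $k$ and $K$ in place of $e^{\eps n}$.

For (i), take the components of $\{t:\tilde P/\tilde Q>3\lambda/2\}$. For (ii), the set $\{y:|\tilde f|\le2\lambda^2,\ |\partial_y\tilde f|\ge\lambda/2\}$ has boundedly many components, each of length at most $8\lambda$.

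For (iii), let $\mu$ be the supremum in the statement. Let $N_\pm(t,\sigma,\rho)$ be the number of components of $\{y:\pm\tilde g(t,y)>\sigma\}$ that have length greater than $\rho$. Then
\[
 \int\tilde g(t,y)\dd y=\int_0^\infty\!\!\int_0^\infty\bigl(N_+-N_-\bigr)(t,\sigma,\rho)\dd\rho\dd\sigma .
\]
For fixed $\sigma$, these sets are defined by $\tilde P>e^\sigma\tilde Q$ or $\tilde Q>e^\sigma\tilde P$. Hence $N_\pm$ is bounded, and each set $\{t:N_\pm\ge i\}$ is a union of boundedly many intervals and points. The total variation of $N_\pm(\cdot,\sigma,\rho)$ is therefore bounded by a constant depending only on $k$.

Moreover, $N_\pm(\cdot,\sigma,\rho)$ vanishes identically unless $(\sigma,\rho)$ lies in $[0,2\lambda]\times[0,1]$ or in $[0,2K]\times[0,\mu]$. Integrating the variations gives the bound $C(\lambda+\mu)$. The error $g-\tilde g$ contributes at most $e^{-3Kn}\le\lambda$.
\end{proof}

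\subsection{The uniform estimate}

\begin{theorem}[Deviations for all parameters simultaneously]\label{thmuniform}
Assume \textup{(H1)--(H4)}. There are $c,C>0$ and a compact neighborhood $J$ of $t_0$ such that, for all $s\in S$, $\theta'\in\TT^{d-1}$, and $n\ge1$,
\[
 \EE_s\,\sup_{t\in J}\ \Leb\bigl\{y\in[0,1]:\chi\bigl(B_n(t,(y,\theta')),\ee\bigr)>e^{-cn}\bigr\}\le Ce^{-cn}.
\]
\end{theorem}
\begin{proof}
We may assume that $n$ is large. Put $U_j=B_j\ee$, and let $\widehat U_j$ be its jet.

\emph{Choice of scales.} Take $c_0$ and $J$ from Lemma~\ref{lemcontraction}. Fix $b>0$ with $b(c_0+2M_0)\le c_0/4$, and set $m=\lfloor bn\rfloor$. Divide $J$ into $O(e^{c_0m/2})$ closed \emph{cells} of length at most $e^{-c_0m/2}$.

Next set $h=\lfloor b'm\rfloor$, with $0<b'<1$. For $j+h\le n$, the $t$-derivatives of $\hat v_{j,j+h}$ and of $\log\chi(B_{j,j+h}^{\mathsf T},\ee)$ are at most $n^Ce^{Ch}$. We fix $b'$ so small that both quantities oscillate by at most $e^{-h}$ on every cell.

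For fixed $y$ and a cell $\mathcal C$, let $\hat b_{j,\mathcal C}$ be the Taylor polynomial in $t$ of $\widehat U_j$, of degree $k$, at the left endpoint of $\mathcal C$. The remainder on $\mathcal C$ is at most $C_ke^{Kn-c_0m(k+1)/2}$. Also $|U_j|\ge e^{-Cn}$ and $|\hat v_{j,j+h}|\le e^{Ch}$. We can thus fix $k$, independently of $n$, so that the normalizations of $\widehat U_j$ and $\hat b_{j,\mathcal C}$ differ on $\mathcal C$ by at most $e^{-h}/|\hat v_{j,j+h}|$.

Shrink $J$ so that Proposition~\ref{proptangency} holds with this $k$ and $\beta=c_0/20$. The preceding choices remain valid. Put $\eta=e^{-c_0h/10}$. The number $\eps>0$ below is chosen last.

\emph{Transversal crossings.} Let $f_j=\langle v_{j,j+h},U_j\rangle/|U_j|$, and set
\[
 \mathcal T(t)=\bigcup_{j\le n-h}\bigl\{y:|f_j|\le\eta^2,\ |\dot f_j|\ge\eta\bigr\}.
\]
For every sample and every $t$, Lemma~\ref{lemtaylor}(ii) gives
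\begin{equation}\label{eqtransversal}
 \Leb\mathcal T(t)\le ne^{\eps n}\eta .
\end{equation}

\emph{Active cells.} Fix $y$. Call a cell \emph{active at time $i+m\le n$} if it contains some $t$ with $\chi(B_{i,i+m},U_i)>2e^{-c_0m}$. This event is $\cF_{i+m}$-measurable. By Lemma~\ref{lemcontraction} and the Markov property, outside an event of probability $Ce^{-c_0m/2}$ we have $\chi(B_{i,i+m},U_i)\le e^{-c_0m}$ at all endpoints of cells.

Apply Lemma~\ref{lemtaylor}(i) to $\chi^2$, with $\lambda=2e^{-2c_0m}$. Outside the preceding event, the covering intervals contain no endpoints, so each lies inside one cell. At most $e^{\eps n}$ cells are then active at time $i+m$.

\emph{Deficient cells.} Call $\mathcal C$ \emph{deficient at time $j\le n-h$} if, at its left endpoint,
\[
 \chi(B_{j,j+h}^{\mathsf T},\ee)>e^{-c_0h}\qquad\text{or}\qquad
 \dist\bigl(\hat v_{j,j+h},Z(\hat b_{j,\mathcal C})\bigr)\le e^{-c_0h/20}.
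\]
The curve $\hat b_{j,\mathcal C}$ is $\cF_j$-measurable. By Lemma~\ref{lemcontraction} and Proposition~\ref{proptangency}, the conditional probability of deficiency given $\cF_j$ is at most $Ce^{-ch}$.

Let $\mathcal B(y)$ be the event that some cell is active at a time $i+m$ and deficient at a time $j\ge i+m$. Conditioning on $\cF_j$ and summing only over active cells, we obtain
\begin{equation}\label{eqbad}
 \PP_s(\mathcal B(y))\le Cne^{-c_0m/2}+Cn^2e^{\eps n}e^{-ch}.
\end{equation}

\emph{Contraction on a nondeficient cell.} Suppose that $\mathcal C$ is not deficient at time $j$, that $t\in\mathcal C$, and that $y\notin\mathcal T(t)$. We claim that
\begin{equation}\label{eqshort}
 \chi(B_{j,j+h},U_j)\le e^{-c_0h/2}.
\end{equation}
Assume first that $|f_j|\le\eta^2$, so that $|\dot f_j|<\eta$. Write $\hat v=\hat v_{j,j+h}(t)$, and let $\hat u$ be the normalization of $\hat b_{j,\mathcal C}(t)$. The choice of $k$ gives
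\[
 |\langle v,u\rangle|\le2\eta,\qquad|\langle\dot v,u\rangle+\langle v,\dot u\rangle|\le2\eta .
\]
These are the inner products of $\hat v$ with $(u,0)$ and $(\dot u,u)$. The two vectors are orthogonal and have length at least one, and their orthogonal complement lies in $Z(\hat b_{j,\mathcal C})$. Thus $\hat v$ is within $3\eta$ of that set. At the left endpoint the distance is at most $4\eta<e^{-c_0h/20}$, a contradiction.

Hence $|f_j|>\eta^2$. Since $|B_{j,j+h}U_j|\ge|f_j|\,|B_{j,j+h}^{\mathsf T}\ee|\,|U_j|$,
\[
 \chi(B_{j,j+h},U_j)\le f_j^{-2}\chi(B_{j,j+h}^{\mathsf T},\ee)\le2\eta^{-4}e^{-c_0h}\le e^{-c_0h/2}.
\]

\emph{The full product.} Suppose that $\mathcal B(y)$ does not occur and that $y\notin\mathcal T(t)$. Cut $\{1,\dots,n\}$ into pieces of length $m$, up to and including the first piece, if any, on which $\chi>2e^{-c_0m}$. After that piece a cell containing $t$ has been active, so it is never again deficient. Cut the remaining times into pieces of length $h$ and use \eqref{eqshort}. Every piece contracts at rate at least $c_0/2$, except possibly the failing piece and a final remainder. These have total length at most $2m$. Therefore
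\[
 \log\chi(B_n,\ee)\le-\tfrac12c_0(n-2m)+2M_0m\le-\tfrac14c_0n .
\]
It follows that
\[
 \sup_{t\in J}\Leb\{y:\chi(B_n,\ee)>e^{-c_0n/4}\}\le\Leb\{y:\mathcal B(y)\text{ occurs}\}+\sup_{t\in J}\Leb\mathcal T(t).
\]
Take expectations and apply Fubini's theorem. Since $m$ and $h$ are comparable to $n$, both \eqref{eqtransversal} and \eqref{eqbad} decay exponentially when $\eps$ is small.
\end{proof}

\section{Sobolev regularity of the top exponent}\label{secsobolev}
The difference of two successive approximations to $L_1$ is small wherever the product contracts. Theorem~\ref{thmuniform} and the variation bound control its derivative as well. Define the smooth functions
\[
 F_n(t)=\int\EE\log\frac{\|B_{n+1}\|}{\|B_n\|}\dd\theta .
\]

\begin{theorem}[Sobolev regularity]\label{thmsobolev}
Let a smooth family satisfy \textup{(H1)--(H4)} at $t_0$. There are $p>1$, $c,C>0$, and a compact neighborhood $J$ of $t_0$ such that $L_1\in W^{1,p}(J)$ and
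\[
 \|L_1-F_n\|_{W^{1,p}(J)}\le Ce^{-cn}\qquad(n\ge1).
\]
In particular, $L_1$ is absolutely continuous on $J$, and $L_1'=\lim_nF_n'$ almost everywhere.
\end{theorem}
\begin{proof}
Stationarity of the letters and invariance of Haar measure give
\[
 F_{n+1}-F_n=\int\EE\,g_n\dd\theta,\qquad
 g_n=\log\frac{\|A_{n+2}B_{n+1}\|}{\|B_{n+1}\|}-\log\frac{\|A_{n+2}B_{n+1}A_1^{-1}\|}{\|B_{n+1}A_1^{-1}\|}.
\]
The functions $g_n$ are uniformly bounded. Let $\sigma_1\ge\sigma_2$ be the two largest singular values of $B_{n+1}$, and write $B_{n+1}=\sigma_1uv^{\mathsf T}+O(\sigma_2)$ with unit vectors $u,v$. Both ratios in $g_n$ equal $|A_{n+2}u|\,(1+O(\sigma_2/\sigma_1))$. Hence
\[
 |g_n|\le C\sigma_2/\sigma_1\le C\chi(B_{n+1},\ee).
\]
By Theorem~\ref{thmuniform},
\begin{equation}\label{eqgn}
 \EE\,\sup_{t\in J}\Leb\{y:|g_n|>Ce^{-cn}\}\le Ce^{-cn}
\end{equation}
for every $\theta'$. In particular, $\sup_J|F_{n+1}-F_n|\le Ce^{-cn}$, so $F_n$ converges uniformly. Its limit is $L_1$, because the Ces\`aro means of $F_n$ converge to $L_1$ by definition.

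Now $2g_n=\log(P/Q)$ with $P=\|B_{n+2}\|^2\|B_{1,n+1}\|^2$ and $Q=\|B_{n+1}\|^2\|B_{1,n+2}\|^2$. Both functions are $n$-regular and at least one. Apply Lemma~\ref{lemtaylor}(iii) for each sample and each $\theta'$, with $\eps$ smaller than the rate in \eqref{eqgn}. Integration gives
\[
 \|F_{n+1}'-F_n'\|_{L^1(J)}\le Ce^{-cn}.
\]
Direct differentiation gives $\|F_n'\|_{L^\infty(J)}\le e^{Cn}$. By H\"older's inequality, $\|F_{n+1}'-F_n'\|_{L^p(J)}$ decays exponentially when $p>1$ is close to one. Summation proves the theorem.
\end{proof}

In dimension two, the hypotheses take a more familiar form. An \emph{invariant family} is a measurable family $(\eta_\theta)$ of probability measures on the projective line such that $A_w(\theta)_*\eta_\theta=\eta_{\theta+a_w}$ almost everywhere, for every loop $w$.

\begin{corollary}[Two-dimensional cocycles]\label{cortwo}
Let $r=2$. Suppose that the cocycle at $t_0$ satisfies \textup{(H1)}, has no invariant family, and is not flat. Then $L_1(t_0)>0$, and Theorem~\ref{thmsobolev} applies.
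\end{corollary}
\begin{proof}
\emph{Holonomy.} Suppose that every $\Gamma_\theta$ preserves a probability measure on the projective line. The set of pairs consisting of a phase and such a measure is compact, so there is a Borel selection. Consider the probabilities on the product of the torus and the projective line that have Haar phase marginal and equal images under $w$ and $w'$ whenever $w\sim w'$. They form a compact convex set, which is nonempty by the selection. The loops preserve this set, and they commute on it because $ww'\sim w'w$. The Markov--Kakutani theorem gives a common fixed point, whose disintegration is an invariant family.

Thus some $\Gamma_{\theta_*}$ preserves no probability measure. Subgroups of $\SL_2(\RR)$ that are not Zariski dense are virtually solvable and do preserve one. This proves (H2).

\emph{Positivity.} We use the classical $L^2$ argument, as in \cite{Goldsheid}. Let $\mathsf U$ be the unitary action of $\hG$, through $\SL_2(\RR)$, on half-densities on the projective line. For some $\rho>0$, every tuple $(g_i)$ near $(\gamma_i)$ satisfies $\|\frac1{q+1}\sum_i\mathsf U(g_i)\|\le1-\rho$. Otherwise there would be tuples tending to $(\gamma_i)$ and unit vectors $f$ with $\|\mathsf U(g_i)f-\mathsf U(g_0)f\|\to0$. A weak limit of the measures $|f|^2$ would be invariant under all $\gamma_0^{-1}\gamma_i$, contrary to Zariski density.

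By Lemma~\ref{lemblocks}, $\|\EE\,\mathsf U(\widehat B_{m\ell})\|\le Ce^{-cm}$. Since $\langle\mathsf U(\widehat B)1,1\rangle\ge\|B\|^{-1}$, we get $\EE\|B_{m\ell}\|^{-1}\le Ce^{-cm}$. Jensen's inequality gives $L_1>0$, and $L_2=-L_1$ gives (H4).
\end{proof}

\begin{remark}[Scope]
The base need not remain ergodic for $t\ne t_0$. The exponent $p$ comes from compactness arguments and is not explicit. Smoothness and (H2) are stronger requirements than those of the H\"older results in \cite{CDKholder,LCZ}, which are therefore not contained in Theorem~\ref{thmsobolev}.
\end{remark}

\section{The density of states of mixed Schr\"odinger operators}\label{secschrodinger}
Schr\"odinger cocycles with a nonconstant potential are flat at no more than finitely many energies under the hypotheses below. Sobolev regularity in the energy then passes to the density of states through the Thouless formula.

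Let $v\in C^\infty(\TT^d,\RR)$ and $\Xi=\TT^d\times[-R,R]$. A point $\xi=(\alpha,\zeta)$ consists of a frequency and a noise value, which may be correlated. The parameter is the energy $E$, and
\[
 A(E,\xi,\theta)=\begin{pmatrix}v(\theta)+\zeta-E&-1\\1&0\end{pmatrix}.
\]
Extend the stationary letters to $\ZZ$. Let $\theta_0$ be an independent Haar phase, and put $\theta_{n+1}=\theta_n+\alpha_n$. The operator and its density of states are
\[
 (Hu)_n=-u_{n+1}-u_{n-1}+(v(\theta_n)+\zeta_n)u_n,\qquad
 \cN(\,\cdot\,)=\EE\langle\delta_0,\mathbf 1_{(\cdot)}(H)\delta_0\rangle .
\]
Under (H1) this model is ergodic, by Lemma~\ref{lemphase}. The Thouless formula \cite{CS} states that $L_1(E)=\int\log|E-E'|\dd\cN(E')$ for every $E$. In particular, $\cN$ has no atoms. Call a state $s$ \emph{noisy} if $\supp\nu_s$ contains two points with the same frequency and different noise values.

\begin{theorem}[Absolute continuity of the density of states]\label{thmschrodinger}
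Let $v$ be smooth and nonconstant. Assume \textup{(H1)} and one of the following:
\begin{enumerate}
\item $s_*$ is noisy, and $\Pi_{s's_*}>0$ for some noisy state $s'$;
\item there is only one state, and the support of its law contains points $(\alpha,\zeta)$ and $(\alpha',\zeta)$ such that $\alpha-\alpha'$ generates a dense subgroup of $\TT^d$.
\end{enumerate}
Then $\cN$ is absolutely continuous. Outside a finite set $\mathcal E$, every energy has a neighborhood on which, for some $p>1$, the exponent $L_1$ is in $W^{1,p}$ and the density of $\cN$ is in $L^p$.

In case \textup{(ii)}, and in case \textup{(i)} with $s'=s_*$, the set $\mathcal E$ is empty. There is then one $p>1$ such that $\cN$ has a density in $L^p(\RR)$ and $L_1\in W^{1,p}_{\mathrm{loc}}(\RR)$.
\end{theorem}

A fixed ergodic frequency with independent, identically distributed, nonconstant bounded noise falls under (i) with one state. The frequency and noise hypotheses of \cite[Theorem~7.1]{LCZ} imply (H1) and (i).

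\begin{proof}
Changing the upper left entry of a transfer matrix by a nonzero amount multiplies it on the left by a nontrivial upper unipotent matrix $N_+$. It equally multiplies it on the right by a nontrivial lower unipotent matrix $N_-$. No probability measure on the projective line is invariant under both an upper and a lower such matrix, and no nonzero element of $\mathfrak{sl}_2$ commutes with both.

\emph{Case \textup{(i)}.} Choose a loop $w$ that begins with one of the two distinguished letters at $s_*$ and ends with one of those at $s'$. If $s'=s_*$, take a single letter. Changing the first or last noise value gives loops with the same translation and with matrix fields $A_wN_-$ and $N_+A_w$. Here $N_\pm$ do not depend on $\theta$. An invariant family would be almost everywhere invariant under both $N_-$ and $N_+$, so there is none. In the same way, a solution $X$ of \eqref{eqflat} commutes with both matrices and hence vanishes. At a flat energy, $A_w$ is therefore independent of $\theta$.

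If $w$ is a single letter, this contradicts the assumption on $v$. In general, $A_w$ is a polynomial in $E$, so infinitely many flat energies would make it independent of $\theta$ for every $E$. Its first row consists, up to sign, of the characteristic polynomials of $H$ on $\{1,\dots,n\}$ and $\{2,\dots,n\}$, where $n$ is the length of $w$. The difference of the traces of these two restrictions is $v(\theta)+\zeta_1$, which is not constant. The set $\mathcal E$ of flat energies is thus finite.

\emph{Case \textup{(ii)}.} The two letters have the same matrix field $A$. An invariant family satisfies $\eta_{\theta+\alpha}=\eta_{\theta+\alpha'}$ and is therefore almost everywhere constant. This constant measure is invariant under every $A(\theta)$. Since $v$ takes two different values, it is invariant under some $N_-$ and $N_+$, which is impossible. Likewise, a solution $X$ of \eqref{eqflat} is constant, and taking traces gives $\partial_iv=0$. No energy is flat.

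\emph{The density of states.} Corollary~\ref{cortwo} applies at each $E_0\notin\mathcal E$. By the Thouless formula, the distribution $L_1'$ is a constant multiple of the Hilbert transform of $\cN$. Away from the spectrum it is smooth and $O(1/|E|)$. Conversely, $\cN$ is a constant multiple of the Hilbert transform of $L_1'$.

Take a smooth cutoff $\varphi$, equal to one near $E_0$, with $\varphi L_1'\in L^p$. The transform of $\varphi L_1'$ is in $L^p$ by the theorem of M.~Riesz, and the transform of $(1-\varphi)L_1'$ is smooth near $E_0$. Hence $\cN$ has an $L^p$ density near $E_0$. Since $\cN(\mathcal E)=0$, it is absolutely continuous. When $\mathcal E$ is empty, a finite cover of the spectrum gives a single $p$.
\end{proof}

\begin{remark}[Flatness is a real obstruction]\label{remflat}
For constant $v$ the cocycle is flat. With an ergodic frequency and Bernoulli noise, it still satisfies (H1), (H2), and (H4) at every energy. For suitable Bernoulli laws, $\cN$ has a nontrivial singular component \cite{CKM}. By the last part of the preceding proof, there is then an energy near which $L_1$ belongs to no $W^{1,p}$ with $p>1$. Thus (H3) cannot be removed from Theorem~\ref{thmsobolev}.
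\end{remark}

Nor can the conclusion be improved to Lipschitz continuity. The following estimate combines Halperin's rare-configuration argument \cite{ST} with a critical point in the phase.

\begin{proposition}[A limit on the Sobolev exponent]\label{propsharp}
Let $d=1$, fix an irrational frequency and a smooth $v$, and let the $\zeta_n$ be independent and uniformly distributed on $\{0,\lambda\}$. For each $p>2$ and all sufficiently large $\lambda$, the measure $\cN$ has no $L^p$ density and $L_1\notin W^{1,p}_{\mathrm{loc}}(\RR)$.
\end{proposition}
\begin{proof}
Let $H_\theta$ be the operator without noise, let $b=2+\|v\|_\infty$, and take $\lambda\ge10b$. The operator $H_\theta+\lambda\langle\delta_0,\cdot\rangle\delta_0$ has a simple isolated eigenvalue $E(\theta)\ge\lambda-b$, which is smooth in $\theta$. Its unit eigenvector satisfies
\[
 \psi=\lambda\psi(0)\sum_{j\ge0}E(\theta)^{-j-1}H_\theta^j\delta_0 .
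\]
Hence $\|\psi\mathbf 1_{|n|>m}\|\le2(2b/\lambda)^{m+1}$ for $m\ge0$, and $|\psi(0)|\ge3/4$.

Let $E_*=\max_\theta E(\theta)$. For small $\eta>0$, we have $|E(\theta)-E_*|\le\eta$ on a set of phases of measure at least $c\sqrt\eta$. Take the least $m$ with $2\lambda(2b/\lambda)^{m+1}\le\eta$. With probability $2^{-2m-1}$, the noise on $\{-m,\dots,m\}$ equals $\lambda$ at the origin and zero elsewhere. On this event and for these phases, $\|(H-E_*)\psi\|\le2\eta$.

Let $\mathsf E$ be the spectral projection of $H$ on $[E_*-8\eta,E_*+8\eta]$. Then $\|\psi-\mathsf E\psi\|\le1/4$, and so $\|\mathsf E\delta_0\|\ge|\langle\mathsf E\psi,\delta_0\rangle|\ge1/2$. Consequently,
\[
 \cN([E_*-8\eta,E_*+8\eta])\ge c\,\eta^{\frac12+\frac{\log4}{\log(\lambda/2b)}} .
\]
An $L^p$ density would bound the left side by $C\eta^{1-1/p}$, which is impossible for $p>2$ and large $\lambda$. The assertion about $L_1$ follows by the Hilbert transform.
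\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Aoun} R.~Aoun, Transience of algebraic varieties in linear groups and application to generic Zariski density, arXiv:1103.0944.
\bibitem{AD} A.~Avila and D.~Damanik, Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling, \emph{Invent. Math.} 172 (2008).
\bibitem{Barrientos} P.~G.~Barrientos, H\"older continuity of Lyapunov exponents for random linear bundle isomorphisms, arXiv:2612.34039.
\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{Bourgain} J.~Bourgain, An application of group expansion to the Anderson--Bernoulli model, \emph{Geom. Funct. Anal.} 24 (2014).
\bibitem{BG} J.~Bourgain and M.~Goldstein, On nonperturbative localization with quasi-periodic potential, \emph{Ann. of Math.} 152 (2000).
\bibitem{CDKmodel} A.~Cai, P.~Duarte, and S.~Klein, Mixed random-quasiperiodic cocycles, arXiv:2109.09544.
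\bibitem{CDKholder} A.~Cai, P.~Duarte, and S.~Klein, Random compositions of quasiperiodic cocycles, arXiv:2611.21556.
\bibitem{CKM} R.~Carmona, A.~Klein, and F.~Martinelli, Anderson localization for Bernoulli and other singular potentials, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{CS} W.~Craig and B.~Simon, Subharmonicity of the Lyaponov index, \emph{Duke Math. J.} 50 (1983).
\bibitem{Goldsheid} I.~Goldsheid, Exponential growth of products of non-stationary Markov-dependent matrices, \emph{Int. Math. Res. Not.} (2022), no.~8.
\bibitem{GS} M.~Goldstein and W.~Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, \emph{Geom. Funct. Anal.} 18 (2008).
\bibitem{GK} A.~Gorodetski and V.~Kleptsyn, Parametric Furstenberg theorem on random products of $\SL(2,\RR)$ matrices, \emph{Adv. Math.} 378 (2021).
\bibitem{GKM} A.~Gorodetski, V.~Kleptsyn, and G.~Monakov, H\"older regularity of stationary measures, arXiv:2209.12342.
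\bibitem{HS} W.~He and N.~de Saxc\'e, Linear random walks on the torus, \emph{Duke Math. J.} 171 (2022).
\bibitem{LePage} \'E.~Le Page, R\'egularit\'e du plus grand exposant caract\'eristique des produits de matrices al\'eatoires ind\'ependantes et applications, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989).
\bibitem{LCZ} Z.~Liu, D.~Chen, and Y.~Zheng, Exponential deviations and H\"older continuity for moving-law mixed cocycles, arXiv:2611.06379.
\bibitem{ST} B.~Simon and M.~Taylor, Harmonic analysis on $\SL(2,\RR)$ and smoothness of the density of states in the one-dimensional Anderson model, \emph{Comm. Math. Phys.} 101 (1985).
\bibitem{Tall} E.~H.~Y.~Tall, Analyticity of Lyapunov exponents for mixed Markov quasi-periodic cocycles, arXiv:2608.01569.
\bibitem{Tits} J.~Tits, Free subgroups in linear groups, \emph{J. Algebra} 20 (1972).
\bibitem{Yomdin} Y.~Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
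\bibitem{Zimmer} R.~J.~Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.
\end{thebibliography}
\end{document}
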